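# Torsion-free one-relator groups are Lewin groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jaikin-Zapirain conjectured that every crossed product of a division ring with a locally indicable group has a Hughes-free division ring of fractions, and that this division ring is universal. We prove both assertions, in every characteristic, for all finitely generated torsion-free one-relator groups. More generally, we prove them for groups with a finite reducible presentation without proper powers. It follows that the group algebras of these groups are coherent over every field.

## 1. Introduction

Let $E$ be a division ring. A *crossed product* $R=E*G$ is a $G$-graded ring with $R_1=E$ in which each $R_g$ contains a unit $\bar g$. Its nonzero homogeneous elements are units, which we call *monomials*.

Suppose that $G$ is locally indicable, and let $\mathcal D\supseteq R$ be a division ring generated by $R$. For $N\le G$, let $\mathcal D_N$ be the division subring generated by $E*N$.

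* $\mathcal D$ is *Hughes-free* if the following holds for every finitely generated $H\le G$, every epimorphism $\phi\colon H\to\mathbb Z$ and every $t$ with $\phi(t)=1$: the powers of $\bar t$ are left linearly independent over $\mathcal D_{\ker\phi}$. Such a division ring is unique if it exists [Hug70].
* $\mathcal D$ is *universal* if $\operatorname{rank}_{\mathcal E}\rho(A)\le\operatorname{rank}_{\mathcal D}A$ for every matrix $A$ over $R$ and every homomorphism $\rho$ from $R$ to a division ring $\mathcal E$.

The group $G$ is *Lewin* if every crossed product $E*G$ has a universal Hughes-free division ring of fractions. Jaikin-Zapirain conjectured that every locally indicable group is Lewin [JZ21].

### Previous results

Lewin treated free groups [Lew74]. J. Lewin and T. Lewin embedded group algebras of torsion-free one-relator groups in division rings [LL78], without establishing Hughes-freeness or universality. Locally indicable amenable groups, residually torsion-free nilpotent groups and free-by-cyclic groups are Lewin by [JZ21]. Locally indicable 3-manifold groups are Lewin by Sánchez-Peralta [SP26].

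More is known about existence alone.

* Jaikin-Zapirain and López-Álvarez proved it for group algebras of all locally indicable groups over fields of characteristic zero [JLÁ20]. Using this, Jaikin-Zapirain and Linton proved that one-relator group algebras are coherent in characteristic zero [JL25].
* In arbitrary characteristic, Fisher and Sánchez-Peralta obtained existence and coherence for group algebras of torsion-free virtually compact special one-relator groups [FS23]. According to the preprints [OAI26], this covers the torsion-free one-relator groups without Baumslag–Solitar subgroups. It cannot cover those that are not residually finite.
* Fisher, Gardam and Sánchez-Peralta proved existence for graphs of groups under additional hypotheses on the edge groups [FGS26].

### New results

Call $G$ *reducible* if there are groups $G_0,\dots,G_n=G$ such that $G_0$ is free of finite rank and
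$$G_i=(G_{i-1}*\langle x_i\rangle)/\langle\!\langle w_i\rangle\!\rangle ,$$
where $w_i$ is neither a proper power nor conjugate into $G_{i-1}$. Every finitely generated torsion-free one-relator group is reducible, with $n\le1$.

**Theorem A.** *Every reducible group is Lewin. In particular, every finitely generated torsion-free one-relator group is Lewin.*

To my knowledge, for general one-relator groups existence was open in positive characteristic, and universality was open even for $\mathbb Q[G]$. We do not settle the conjecture for all locally indicable groups.

**Corollary B.** *If $G$ is reducible and $K$ is any field, then $K[G]$ is coherent.*

**Corollary C.** *Let $G$ be reducible, let $C_*$ be a chain complex of finitely generated free $\mathbb C[G]$-modules, and let $V$ be a finite-dimensional complex representation of $G$. Then*
$$\dim_{\mathbb C}H_i(C_*\otimes_{\mathbb C[G]}V)\ \ge\ \dim V\cdot b_i^{(2)}(C_*).$$

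### Method

Kielak and Sun [KS21] prove that twisting by a representation does not change the normalised $\ell^2$-rank over a locally indicable group. They expand along a map $H\to\mathbb Z$, observe that complexity drops unless the expansion has a single term, and invert the extreme term.

We use this idea twice. Section 2 reverses their implication: a rank function that is unchanged by twisting must come from a Hughes-free division ring. Section 3 applies the same kind of induction to 2-cells. It shows that, after repeatedly passing to long pieces of infinite cyclic covers and discarding a small proportion of cells, the presentation complex collapses to a graph. In Section 4 the resulting free groups supply a rank function that is both invariant under twisting and universal.

The complexity induction originates in [Hug70, DHS04], and Theorem 2.1 is modelled on the criterion for $*$-regular rings in [JLÁ20]. The nested induction in Section 3 is inspired by Brodskiĭ [Bro84] and by Howie's towers [How81]. Related approximations for these groups appear in the work of Poulin and Wróbel on cost [PW26] and in Son's proof of their soficity [Son26]. We do not use those approximations.

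### Quoted results

The proof of Theorem A uses two results.

**(F1)** Free groups are Lewin [Lew74; JZ21, Theorem 1.1].

**(F2)** Let $A$ be locally indicable, and let $w\in A*\langle x\rangle$ be neither a proper power nor conjugate into $A$. Then $(A*\langle x\rangle)/\langle\!\langle w\rangle\!\rangle$ is locally indicable and contains $A$. Suppose that $w$ is a shortest word in its conjugacy class, written in $x$ and generators of $A$. Then no nonempty proper cyclic subword of $w$ is trivial in the quotient.

For (F2), see [How81, Theorem 4.3] and [How82, Proposition 3.3 and Theorem 4.2]. This form of the subword assertion is recorded in [PW26, §2]. For free $A$ it is Weinbaum's theorem [Wei72].

## 2. A twisting criterion

Fix a nonprincipal ultrafilter $\mathfrak u$ on $\mathbb N$. The variable $z$ is always central.

Let $U$ be a ring with a Sylvester matrix rank function $\operatorname{rk}$. For a matrix $B=\sum B_iz^i$ over $U[[z]]$, let $B_{[k]}=(B_{j-i})_{0\le i,j<k}$ be its upper triangular block Toeplitz matrix. The map $B\mapsto B_{[k]}$ respects sums and products, so
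$$\operatorname{rk}^z(B)=\lim_{k\to\mathfrak u}\operatorname{rk}(B_{[k]})/k$$
is a Sylvester rank function on $U[[z]]$. The ranks of $(zB)_{[k]}$ and $B_{[k]}$ differ by a bounded amount. Hence $\operatorname{rk}^z(zB)=\operatorname{rk}^z(B)$, and $\operatorname{rk}^z$ extends to $U(\!(z)\!)$.

Given a ring homomorphism $\iota\colon E*G\to U$, a subgroup $H\le G$ and a homomorphism $\phi\colon H\to\mathbb Z$, define the *twist*
$$\iota_\phi\colon E*H\to U(\!(z)\!),\qquad \iota_\phi(r)=\iota(r)z^{\phi(h)}\quad(r\in R_h).$$

**Theorem 2.1.** *Let $G$ be locally indicable. Suppose that in $U$ every element of rank $0$ is zero and every element of rank $1$ is invertible. Suppose also that*
$$\operatorname{rk}^z(\iota_\phi A)=\operatorname{rk}(\iota A)\tag{T}$$
*for all finitely generated $H\le G$, all epimorphisms $\phi\colon H\to\mathbb Z$, and all matrices $A$ over $E*H$. Then $\iota$ is injective, and the division closure $\mathcal D$ of its image in $U$ is a Hughes-free division ring.*

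*Proof.* An *expression* is a formal term built from monomials, its *leaves*, by sums, products and inverses. It is *defined* under a ring homomorphism if every value that it asks to invert is invertible. The elements of $\mathcal D$ are the values of expressions defined under $\iota$. We write $b$ for the value under $\iota$, and $b(z)$ for the value under $\iota_\phi$.

**Comparison of ranks.** If $b$ has its leaves in $E*H$ and is defined under both maps, then
$$\operatorname{rk}(b)=\operatorname{rk}^z(b(z)).\tag{1}$$
To see this, construct a row $u$, a square matrix $P$ and a column $v$ over $E*H$ such that, wherever $b$ is defined, $P$ is invertible and $b=uP^{-1}v$. For a leaf $\gamma$, take $(1,1,\gamma)$. For a sum, a product and an inverse, take respectively
$$\left((u\ \ u'),\begin{pmatrix}P&0\\0&P'\end{pmatrix},\binom v{v'}\right),\quad
\left((u\ \ 0),\begin{pmatrix}P&-vu'\\0&P'\end{pmatrix},\binom 0{v'}\right),\quad
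\left((0\ \ {-1}),\begin{pmatrix}P&v\\u&0\end{pmatrix},\binom01\right).$$
The rank of $\left(\begin{smallmatrix}P&v\\u&0\end{smallmatrix}\right)$ is the size of $P$ plus the rank of $b$. Thus (T) gives (1).

**Complexity.** Give each expression an ordinal complexity by
$$c(\gamma)=1,\qquad c(a+b)=c(a)\oplus c(b),\qquad c(ab)=\omega^{c(a)\oplus c(b)},\qquad c(a^{-1})=\varepsilon_{c(a)}.$$
Here $\oplus$ is the natural sum, which is strictly increasing in each argument, and $\varepsilon_\alpha\ge\alpha$ is the $\alpha$-th epsilon number. The ordinals below $\omega^\alpha$ are closed under $\oplus$. Those below $\varepsilon_\alpha$ are closed under $\oplus$ and under $\beta\mapsto\omega^\beta$. Subexpressions of $a$ have complexity at most $c(a)$.

We prove by induction on $c(a)$ that every expression $a$ defined under $\iota$ has zero or invertible value.

**Normalisation.** Associate to $a$ a connected graph with an initial and a terminal vertex. A leaf is one oriented labelled edge. Sums are connected in parallel and products in series. Inversion exchanges the two distinguished vertices.

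Choose a monomial $\gamma_p$ at each vertex $p$, and replace the label $\gamma$ of each edge $p\to q$ by $\gamma_p\gamma\gamma_q^{-1}$. This multiplies the value of every subexpression on both sides by units, and does not change complexity. We may therefore assume that all labels on a spanning tree are $1$.

Let $H$ be generated by the degrees of the labels. If $H=1$, then $a\in\iota(E)$ and we are done. Otherwise choose an epimorphism $\phi\colon H\to\mathbb Z$. It defines an integral cochain on the graph. This cochain is nonzero and vanishes on a spanning tree, so it is not a coboundary.

Call a subexpression $b$ *homogeneous* if the cochain is a coboundary on the graph of $b$. Relabelling by powers of $z$ then shows that $b(z)$ is defined and equals $bz^m$, where $m$ is the potential difference between the two distinguished vertices. Products and inverses of homogeneous expressions are homogeneous. So is a sum of two homogeneous expressions with the same $m$. The expression $a$ is not homogeneous.

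**Claim.** Every subexpression $b$ of $a$ is defined under $\iota_\phi$. Each nonzero coefficient of $b(z)$ is the value of a defined expression of complexity at most $c(b)$, and of complexity less than $c(b)$ if $b$ is not homogeneous.

We argue by structural induction. The homogeneous case is clear, so suppose that $b$ is not homogeneous.

* Let $b=b'+b''$. Either one summand is not homogeneous, or both are homogeneous with different exponents. In each case the strict bound follows.
* Let $b=b'b''$. One factor is not homogeneous. Each coefficient is therefore a finite sum of products of complexity less than $\omega^{c(b')\oplus c(b'')}$, and such a sum has complexity less than $c(b)$.
* Let $b=(b')^{-1}$. Then $b'$ is not homogeneous, and $b'(z)\ne0$ by (1). Its lowest coefficient $b'_m$ has an expression of complexity less than $c(b')\le c(a)$, so it is invertible by the main induction. Hence $b'(z)$ is invertible. The coefficients of its inverse are obtained by finitely many sums and products from $-1$, $(b'_m)^{-1}$ and the coefficients of $b'(z)$. They have complexity less than $\varepsilon_{c(b')}=c(b)$.

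This proves the claim. By the main induction, every nonzero coefficient of $a(z)$ is invertible. So $a(z)$ is zero or invertible, and by (1) so is $a$. Thus $\mathcal D$ is a division ring.

For Hughes-freeness, let $b=\sum b_i\bar t^{\,i}$ with $b_i\in\mathcal D_{\ker\phi}$ not all zero. Choose expressions for the $b_i$ with leaves in $E*\ker\phi$. Then $b(z)=\sum b_i\bar t^{\,i}z^i$ is invertible, so $b\neq0$ by (1).

Injectivity follows by induction on the size of the support of a nonzero $r\in R$. Multiply by a monomial so that the support contains $1$. If it contains another element, map the subgroup it generates onto $\mathbb Z$ and write $r=\sum r_i\bar t^{\,i}$ accordingly. Each $r_i$ has smaller support, so the independence just proved gives $\iota(r)\neq0$. ∎

## 3. Collapsible towers

### 3.1. Statement

A *complex* is a finite combinatorial 2-complex, possibly disconnected, whose faces are attached along nonempty cyclically reduced loops. A loop is *essential* if it is not null-homotopic.

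A complex is *tight* if every nonempty proper closed subpath of a face boundary, read cyclically, has infinite order in the fundamental group. Finite subcomplexes of covers of a tight complex are tight.

An edge is *bare* if it lies in no face. A *handle* is a pair $(e,f)$ in which the edge $e$ is traversed by the face $f$ and by no other face. Its *length* is the number of times that $f$ traverses $e$. A complex is *reducible* if successive deletions of handles turn it into a graph. It is *collapsible* if handles of length one suffice.

Handles $(e_j,f_j)$ attached to a complex $A$ are *parallel* if the $e_j$ are distinct new edges with endpoints in $A$, and $\partial f_j\subseteq A\cup e_j$.

An integral 1-cocycle $\phi$ on $X$ defines a cover $X_\phi$ with vertices $(v,h)$, $h\in\mathbb Z$, in which a lift of $e$ raises the height $h$ by $\phi(e)$. The *window* $X_\phi[L]$ is the largest subcomplex whose vertices have heights in $\{1,\dots,L\}$. For $\phi=0$ it is $LX$, the disjoint union of $L$ copies of $X$. Windows of collapsible complexes are collapsible.

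A *tower* $Y\to X$ is a finite composition of passages to windows and deletions of faces. Its *degree* $d$ is the product of the window lengths. Each vertex of $X$ has exactly $d$ lifts. A lift of an oriented edge or of a based face is determined by its initial vertex, so each cell has at most $d$ lifts. The *loss* of the tower is $|X|-|Y|/d$, where $|\cdot|$ counts cells.

**Theorem 3.1.** *A tight reducible complex $X$ has towers $Y\to X$ of arbitrarily small loss with $Y$ collapsible.*

### 3.2. An induction principle

A *marked complex* $\mathbf X=(X,\Lambda)$ is a complex with a finite indexed family of loops, called *marks*. The marks of $\mathbf X_\phi[L]$ are all the closed lifts of marks that lie in the window. Unmarked complexes are given the empty family.

For a function $\mu$ from isomorphism classes of marked complexes to $[0,\infty]$, put
$$\mu_\phi(\mathbf X)=\limsup_{L\to\infty}\mu(\mathbf X_\phi[L])/L.$$
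Call $\mu$ *admissible* if it satisfies the following conditions.

* **(A0)** $\mu(X)=0$ when $X$ is collapsible and unmarked.
* **(A1)** $\mu(\mathbf X)\le\mu(\mathbf X')+1$ when $\mathbf X'$ results from deleting one face or one mark.
* **(A2)** $\mu(\mathbf X)\le\mu_\phi(\mathbf X)$ for every cocycle $\phi$.

Let $\delta$ be the pointwise supremum of all admissible functions. It is admissible, and it is bounded by the number of faces and marks. Our induction principle is that **every admissible function is at most $\delta$**. All suprema below are taken in $[0,\infty]$, so negative terms are ignored.

Let $\nu(X)$ be the infimum of the losses of collapsible towers over $X$, ignoring marks. It clearly satisfies (A0) and (A1). A tower of loss $\ell$ over $X_\phi[L]$ gives one of loss $\ell/L+O(1/L)$ over $X$, which proves (A2). Thus $\nu\le\delta$, and it suffices to prove that $\delta(X)=0$ for tight reducible $X$.

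If $\mu$ is subadditive under disjoint unions, then
$$\mu_{k\phi}(\mathbf X)\le\mu_\phi(\mathbf X)\qquad(0\ne k\in\mathbb Z).\tag{2}$$
Indeed, sorting heights modulo $|k|$ decomposes $\mathbf X_{k\phi}[L]$ into $|k|$ windows for $\phi$. Their lengths sum to $L$ and differ by at most one.

**Lemma 3.2.** *For unmarked complexes:*

1. *$\delta(X\sqcup X')\le\delta(X)+\delta(X')$.*
2. *Attaching bare edges and parallel handles of length one does not increase $\delta$.*

*Proof.* All functions in this proof ignore marks. The function $X\mapsto\delta(nX)/n$ is admissible, as one sees by performing each operation on all copies. Hence $\delta(nX)\le n\delta(X)$.

The function $X\mapsto\sup_C\delta(X\sqcup C)$, with $C$ collapsible, is admissible: extend cocycles by zero on $C$. Hence $\delta(X\sqcup C)\le\delta(X)$.

Now consider $X\mapsto\sup_{X'}\bigl(\delta(X\sqcup X')-\delta(X')\bigr)$. It satisfies (A0) by the last inequality, and (A1) is clear. For (A2), extend cocycles by zero on $X'$ and use $\delta(LX')\le L\delta(X')$. This proves part 1.

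For part 2, let $\mu(X)$ be the supremum of $\delta(Z)$ over all such enlargements $Z$ of $X$. Conditions (A0) and (A1) are clear. Every cocycle on $X$ extends to $Z$, and a window of $Z$ is an enlargement of the same kind of the corresponding window of $X$. This gives (A2). ∎

**Lemma 3.3.** *If all marks are essential, then $\delta(X,\Lambda)\le\delta(X)$.*

*Proof.* Let $\mu(X)$ be the supremum of $\delta(X,\Lambda)$ over all finite families of essential loops. Essential loops remain essential when a face is deleted, and their closed lifts are essential. So (A1) and (A2) hold.

For (A0), define the *excess* of a nonempty cyclically reduced loop in a graph to be its length minus the number of distinct vertices it visits. We prove the following statement by induction on $q\geq0$.

> Let $X$ be collapsible, with a cellular map to a finite graph $\Gamma$. Suppose that the image of each mark is freely homotopic to a nonempty cyclically reduced loop of excess less than $q$. Then $\delta(X,\Lambda)=0$.

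This suffices, because a collapsible complex deformation retracts to a graph. For $q=0$ there are no marks.

For $q>0$, assign distinct powers of $2$ to the edges of $\Gamma$. This cocycle is nonzero on every embedded cycle. Every nonempty cyclically reduced loop contains an embedded cycle as a subpath. Any closed lift of it therefore visits more vertices, and so has smaller excess.

Pull the cocycle back to $X$. Each window of $X$ maps to a finite subgraph of the cover of $\Gamma$, and satisfies the hypothesis with $q-1$. Now apply (A2). ∎

### 3.3. Deleting a handle

Theorem 3.1 follows by applying the next proposition repeatedly.

**Proposition 3.4.** *If $X$ is tight and $X'$ results from deleting a handle, then $\delta(X)\le\delta(X')$.*

*Proof.* We induct on the length $l$. Lemma 3.2 covers $l=1$, so assume that $l\ge2$ and that the proposition holds for shorter handles.

Say that a cocycle *splits* a handle $(e,f)$ if a lift of $f$ traverses at least two different lifts of $e$. We shall use the following observation.

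> $(*)$ When bounding $\delta$ from above on a subcomplex of a window of a tight complex, we may delete all lifts of any split handle of length $l$.

Indeed, take the highest remaining lift of $f$, and the highest lift of $e$ that it traverses. No lower lift of $f$ traverses this edge. The pair is thus a handle of length less than $l$, and can be deleted by induction. Repeat, and finally delete the bare lifts of $e$ using Lemma 3.2.

If the handle is not split, the lifts of $f$ in the window belong to distinct handles of length $l$. The remaining lifts of $e$ are bare, and we delete those too.

The first two steps concern a special kind of handle, of even length $l=2m$. A *socket* is an $m$-tuple of loops at a common vertex. Its *weight* under a cocycle is the sum of the values on these loops. A *bridge* from a socket $(a_1,\dots,a_m)$ to a socket $(b_1,\dots,b_m)$ in a disjoint complex is a handle with boundary
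$$a_1\,e\,b_1\,e^{-1}\cdots a_m\,e\,b_m\,e^{-1}.$$
If the two weights sum to zero, cocycles on the two sides extend over the bridge with value $0$ on $e$. The bridge is then split unless the cocycle vanishes on all $2m$ loops.

A family of sockets is *subordinate* to $\Lambda$ if their first loops are distinct members of the indexed family $\Lambda$.

**Step 1: sockets of nonzero weight.** Fix a complex $C$, a cocycle $\phi$ on it, and sockets $\sigma_1,\dots,\sigma_k$ of nonzero weights $\theta_1,\dots,\theta_k$, where $k\ge1$. Put $\tau=\delta_\phi(C)$, so that $\delta(C)\le\tau<\infty$.

Given a complex $B$ with sockets $\beta_1,\dots,\beta_r$, form $Z(B;\beta)$ as follows. Take copies $B^1,\dots,B^k$ of $B$ and copies $C^1,\dots,C^r$ of $C$. For all $i,j$, attach a bridge from $\sigma_j$ in $C^i$ to $\beta_i$ in $B^j$.

We claim that if $Z=Z(B;\beta)$ is tight and $\beta$ is subordinate to $\Lambda$, then
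$$\delta(Z)\le k\,\delta(B,\Lambda)+r\tau.\tag{3}$$
For $\mathbf B=(B,\Lambda)$, let $\mu(\mathbf B)$ be the supremum of $(\delta(Z)-r\tau)/k$ over all such families $\beta$. We must show that $\mu$ is admissible. It is subadditive by Lemma 3.2, so (2) applies to it.

If there are no marks, then $Z=kB$. This gives (A0). Deleting a face of $B$ deletes $k$ faces of $Z$. To delete the mark belonging to $\beta_i$, delete the $k$ corresponding bridge faces and then their bare edges. This separates off $C^i$, which contributes at most $\tau$. Thus (A1) holds.

For (A2), let $\psi$ be a cocycle on $B$, and let $\eta_i$ be the weight of $\beta_i$. Call $i$ *active* if $\eta_i\ne0$. Since the $\theta_j$ may differ, we need a preliminary cover before we can combine $\phi$ and $\psi$.

Let $\chi_j$ be the cocycle on $Z$ that is $1$ on the bridge edges $(i,j)$ with $i$ active, and $0$ on all other edges. Take successive windows of lengths $M_1,\dots,M_k$ for the pullbacks of $\chi_1,\dots,\chi_k$. The resulting complex $Z'$ has sheets indexed by $n\in\prod_j\{1,\dots,M_j\}$. Each sheet contains copies $B^j_n$ and $C^i_n$, together with the inactive bridges. For active $i$, a bridge joins $C^i_n$ to $B^j_{n+\mathbf 1_j}$ whenever both sheets exist. Here $\mathbf 1_j$ is the $j$-th unit vector.

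Put $\theta^n=\prod_j\theta_j^{n_j}$. Define a cochain on $Z'$ to be
$$\theta^n\psi\ \text{ on }B^j_n,\qquad -\eta_i\theta^n\phi\ \text{ on }C^i_n,\qquad 0\ \text{ on the bridge edges}.$$
At an inactive bridge both weights vanish. At an active bridge they are $-\eta_i\theta^n\theta_j$ and $\theta^{n+\mathbf 1_j}\eta_i$. So this cochain is a cocycle, and it splits every active bridge.

Take its window of length $L$. Delete the lifts of split bridges by $(*)$, and delete the bare bridge edges. Different sheets are now disconnected from one another. The part over sheet $n$ consists of:

* $k$ copies of $B_{\theta^n\psi}[L]$;
* one window $C_{-\eta_i\theta^n\phi}[L]$ for each active $i$;
* $L$ copies of $C$ for each inactive $i$;
* the surviving bridges.

For inactive $i$, consider the copy of $C$ at height $h$. If all loops of $\beta_i$ lift at height $h$ to closed loops in the window, then all $k$ of its bridges survive. Otherwise none survives.

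The part over sheet $n$ is therefore a disjoint union of windows of $C$, copies of $C$, and one tight complex $Z(B_{\theta^n\psi}[L];\beta')$. The sockets $\beta'$ are subordinate to the lifted marks. By Lemma 3.2 and (2), the value of $\delta$ on this part is at most
$$k\,\mu(\mathbf B_{\theta^n\psi}[L])+rL\tau+o(L).$$
Sum over $n$, divide by $L$, and use (A2) for $\delta$ and (2) for $\mu$. This gives
$$\delta(Z')\le M_1\cdots M_k\bigl(k\mu_\psi(\mathbf B)+r\tau\bigr).$$
This holds for all $M_1,\dots,M_k$. Applying (A2) another $k$ times gives $\delta(Z)\le k\mu_\psi(\mathbf B)+r\tau$. Hence $\mu$ satisfies (A2), which proves (3).

**Step 2: arbitrary bridges.** Fix a complex $B$ with a socket $\beta$ whose first loop is essential. Given a complex $A$ with sockets $\alpha_1,\dots,\alpha_k$, form a *star* $S$ by bridging each $\alpha_j$ to $\beta$ in its own copy of $B$.

For $\mathbf A=(A,\Lambda)$, let $\mu(\mathbf A)$ be the supremum of $\delta(S)-k\delta(B)$ over all tight stars whose sockets are subordinate to $\Lambda$. Conditions (A0) and (A1) follow as in Step 1.

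For (A2), let $\phi$ be a cocycle on $A$. Suppose that $k_0$ of the sockets have weight zero. Let $C\subseteq S$ be the star formed from these sockets, and extend $\phi$ by zero to $C$.

After deleting split bridges and bare bridge edges, $C_\phi[L]$ becomes a star over $A_\phi[L]$ with subordinate sockets, together with some separate copies of $B$. There are $Lk_0$ copies of $B$ in all. Thus
$$\delta_\phi(C)\le\mu_\phi(\mathbf A)+k_0\delta(B).$$
If $k_0<k$, apply (3) with $r=1$ to $C$ and the remaining sockets, and then apply Lemma 3.3. We obtain
$$\delta(S)\le(k-k_0)\delta(B)+\delta_\phi(C)\le k\delta(B)+\mu_\phi(\mathbf A).$$
If $k_0=k$, the same inequality follows from (A2) for $\delta$. So $\mu$ is admissible.

In a tight complex, every loop in a socket of a bridge is essential. Taking $k=1$ and using Lemma 3.3, we conclude that
$$\delta(A\cup\text{bridge}\cup B)\le\delta(A)+\delta(B)\tag{4}$$
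whenever the union is tight and the bridge has length $l$.

We now return to the given handle $(e,f)$ of $X$. Write
$$\partial f=e^{s_1}c_1\cdots e^{s_l}c_l,\qquad s_i=\pm1,\qquad s=\sum s_i,$$
where the $c_i$ are paths in $X'$.

**Step 3: $s=0$.** The cochain $\phi$ that is $1$ on $e$ and $0$ elsewhere is a cocycle. If it splits the handle, then $(*)$ gives $\delta(X_\phi[L])\le L\delta(X')$. Otherwise $X_\phi[L]$ is a chain of $L$ copies of $X'$ joined by bridges of length $l$, and (4) gives the same bound. Now apply (A2).

**Step 4: $s\ne0$.** We first choose an essential loop $\lambda$ in $X'$, called the *witness*.

If the signs are not all equal, choose $i$ with $s_{i+1}=-s_i$, and put $\lambda=c_i$. This loop is essential by tightness.

If all signs are equal, we may assume that they are positive. Then some $\lambda=c_ic_1^{-1}$ is essential. Otherwise the proper closed subpath $ec_1$ would satisfy $(ec_1)^l=1$, contrary to tightness.

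Define the witness of any handle with the same sign sequence by the same formula. For $\mathbf A=(A,\Lambda)$, consider all tight complexes $Z$ obtained from $A$ by attaching parallel handles with this sign sequence, whose witnesses are distinct members of $\Lambda$. Let $\mu(\mathbf A)$ be the supremum of $\delta(Z)$.

Since $s\ne0$, each handle is attached to a single component of $A$. Hence $\mu$ is subadditive. Condition (A0) is clear. So is (A1), since deleting a mark requires us to delete at most one handle face and its bare edge.

For a cocycle $\phi$ on $A$, the cocycle $s\phi$ extends to $Z$: give each handle edge the value $-\sum_i\phi(c_i)$, computed from its own face. In a window, delete the lifts of split handles and the bare handle edges. What remains consists of parallel handles over $A_{s\phi}[L]$ with the given sign sequence. Their witnesses are distinct closed lifts of marks. Therefore
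$$\delta(Z)\le\mu_{s\phi}(\mathbf A)\le\mu_\phi(\mathbf A).$$
Thus $\mu$ is admissible, and Lemma 3.3 gives $\delta(X)\le\delta(X',\{\lambda\})\le\delta(X')$. ∎

## 4. Proof of Theorem A

Let $G$ be reducible and let $R=E*G$. Choose each $w_i$ to be a shortest word in its conjugacy class. By (F2), $G$ is locally indicable, and its one-vertex presentation complex $X$ is tight and reducible.

### 4.1. Construction of a rank function

Let $Y\to X$ be a collapsible tower of degree $d$ and loss $\ell$. Let $\Phi$ be the group generated by the edges of $Y$, with the face boundaries as relators. Collapsibility lets us eliminate the relators one at a time, so $\Phi$ is free. The tower induces a homomorphism $\pi\colon\Phi\to G$.

The subring
$$\widehat R=\bigoplus_{u\in\Phi}R_{\pi(u)}\,u\ \subseteq\ R[\Phi]$$
is a crossed product $E*\Phi$. Sending every $u$ to $1$ gives a homomorphism $p\colon\widehat R\to R$. By (F1), $\widehat R$ has a universal Hughes-free division ring $\mathcal F$.

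For each $g\in G$, fix a word $v_g$ representing it, with $v_1$ empty. If a word $v$ lifts to $Y$ starting at the vertex $y$, write $yv$ for the endpoint of the lift and $u(y,v)\in\Phi$ for its class. Define an additive map $T\colon R\to M_d(\widehat R)$ by
$$T(r)=\sum_y r\,u(y,v_g)\,\mathbf e_{y,\,yv_g}\qquad(r\in R_g).$$
Here the $\mathbf e_{y,y'}$ are matrix units, and the sum runs over the vertices at which $v_g$ lifts. Note that $T(1)=I$.

Each generator acts on the vertices of $Y$ by a partial injection, undefined at no more than $\ell d$ vertices. Each relator lifts to a face at all but at most $\ell d$ vertices.

The word $v_gv_hv_{gh}^{-1}$ is freely equal to a fixed product of conjugates of relators and their inverses. So, outside a set of $O(\ell d)$ starting vertices, $v_gv_h$ and $v_{gh}$ lift to homotopic paths with the same endpoints. For fixed $r,r'\in R$, it follows that $T(r)T(r')-T(rr')$ has $O(\ell d)$ nonzero rows. The implied constant does not depend on $Y$.

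By Theorem 3.1, choose collapsible towers $Y_n$ with losses tending to zero. Let $d_n$, $\mathcal F_n$ and $T_n$ be the associated data. On $\prod_nM_{d_n}(\mathcal F_n)$ take the Sylvester rank function
$$\operatorname{rk}=\lim_{n\to\mathfrak u}\frac{\operatorname{rank}_{\mathcal F_n}}{d_n},$$
and let $U$ be the quotient by the ideal of elements of rank zero. An element of rank one in $U$ is invertible, since its representatives can be made invertible by changes of negligible normalised rank. The maps $T_n$ induce a ring homomorphism $\iota\colon R\to U$.

### 4.2. Invariance under twisting

We verify (T). Let $\phi\colon H\to\mathbb Z$, and let $A$ be a matrix over $E*H$. Decompose $A=\sum A_i$ by $\phi$-degree.

Fix $n$. The entries of $T_n(A)$ are supported in a finitely generated subgroup $\Phi'\le\pi^{-1}(H)$. Put $\psi=\phi\pi$ on $\Phi'$, and let $\mathcal F'\subseteq\mathcal F_n$ be the division subring generated by $E*\Phi'$.

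The twist $ru\mapsto ru\,z^{\psi(u)}$ extends to an embedding $\mathcal F'\to\mathcal F_n(\!(z)\!)$. This is clear if $\psi=0$. Otherwise choose $t$ such that $\psi(t)$ generates the image of $\psi$. By Hughes-freeness, $\mathcal F'$ is the Ore division ring of fractions of the skew Laurent polynomial ring $(\mathcal F_n)_{\ker\psi}[\bar t^{\pm1}]$. The homomorphism
$$\sum a_i\bar t^{\,i}\longmapsto\sum a_i\bar t^{\,i}z^{i\psi(t)}$$
is injective on this ring, so it extends to $\mathcal F'$.

Embeddings of division rings preserve rank. Hence $\sum T_n(A_i)z^i$ has rank $r_n:=\operatorname{rank}_{\mathcal F_n}T_n(A)$ over $\mathcal F_n(\!(z)\!)$. Multiply it by a fixed power of $z$ to obtain a polynomial matrix $B_n$ of degree at most $D$, with $D$ independent of $n$. For $k>D$,
$$(k-D)\,r_n\ \le\ \operatorname{rank}_{\mathcal F_n}(B_n)_{[k]}\ \le\ k\,r_n.$$
For the lower bound, choose $r_n$ independent rows of $B_n$ and multiply them by $z^i$ for $0\le i<k-D$. The resulting rows are independent over $\mathcal F_n$ and are unaffected by truncation. For the upper bound, the row module of $B_n$ over the principal ideal domain $\mathcal F_n[[z]]$ has $r_n$ generators.

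Divide by $kd_n$, let $n\to\mathfrak u$, and then let $k\to\infty$. This proves (T).

By Theorem 2.1, $R$ has a Hughes-free division ring of fractions $\mathcal D\subseteq U$. By Gaussian elimination, $\operatorname{rk}$ restricts to $\operatorname{rank}_{\mathcal D}$.

### 4.3. Universality

Let $\rho\colon R\to\mathcal E$ be a homomorphism to a division ring. By passing to a submatrix, it suffices to consider an $a\times a$ matrix $A$ with $\rho(A)$ invertible, and to prove that $\operatorname{rk}(\iota A)=a$.

Write $A=\sum_gA_g$ in homogeneous components. In any tower $Y\to X$, call a vertex $y$ *good* if $v_g$ lifts at $y$ whenever $A_g\ne0$. To a good vertex associate the $a$ rows of the block row
$$\sum_g\rho(A_g)\,\mathbf e_{y,\,yv_g}.$$
We claim that all these rows together are left linearly independent over $\mathcal E$. We use the classical argument for infinite cyclic covers; compare [HS83].

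Induct on the number of steps in the tower. For $Y=X$, the rows are those of $\rho(A)$. Deleting a face changes nothing. Suppose that the claim holds for $Y$, and consider a window $Y_\chi[L]$.

A good vertex $(y,h)$ of the window lies over a good vertex $y$. Identify the block column $(y',h')$ with $z^{h'}$ times the block column $y'$. The rows at $(y,h)$ then become $z^h$ times the rows of
$$\sum_g\rho(A_g)\,z^{\chi(y,v_g)}\,\mathbf e_{y,\,yv_g},$$
where $\chi(y,v_g)$ is the value of $\chi$ on the lifted path.

A nontrivial dependence in the window would give a nontrivial dependence among these rows over $\mathcal E[z^{\pm1}]$. Divide its coefficients by their largest common power of $z-1$, and set $z=1$. This gives a nontrivial dependence in $Y$, a contradiction. The claim follows.

All but $o(d_n)$ vertices of $Y_n$ are good, and the rows above are rows of $\rho p(T_n(A))$. By universality of $\mathcal F_n$,
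$$\operatorname{rank}_{\mathcal F_n}T_n(A)\ \ge\ \operatorname{rank}_{\mathcal E}\rho p(T_n(A))\ \ge\ a\,(1-o(1))\,d_n.$$
Therefore $\operatorname{rk}(\iota A)=a$. This proves Theorem A. ∎

## 5. The corollaries

*Proof of Corollary B.* Put $R=K[G]$, and let $\mathcal D$ be given by Theorem A. With $\mathcal D$ available, the argument of Jaikin-Zapirain and Linton [JL25] applies. We include it for completeness.

Each face of $X$ lifts to an embedded cycle in the Cayley graph. Hence the Fox derivative $\partial w_i/\partial x_i$ is nonzero in $R$. Also $\partial w_i/\partial x_j=0$ for $j>i$. So the second cellular differential is injective with coefficients in any module on which all nonzero elements of $R$ act injectively. Applying this to $R$ shows that $\operatorname{cd}_K G\le2$. Thus $R$ has global dimension at most $2$.

Choose a Conradian right order on $G$. Gräter proved that the right action of $R$ on the space $K(\!(G)\!)$ of series with well-ordered support extends to the Hughes-free division ring whenever that ring exists [Grä20, §8]. So $\mathcal D$ embeds in $K(\!(G)\!)$ as a right $R$-module.

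For a left $R$-module $M$, the diagonal module $\mathcal D\otimes_KM$ therefore embeds in the space of such series with coefficients in $M$, with action $(m\cdot h)g=(g^{-1}m)\cdot hg$. Let $\xi\ne0$ be such a series, with least support element $h$, and let $0\neq r\in R$. Choose $g\in\operatorname{supp}r$ minimising $hg$. Exactly one term contributes to the coefficient of $hg$ in $\xi r$, so $\xi r\ne0$. It follows that
$$\operatorname{Tor}_2^R(\mathcal D,M)\cong H_2(G;\mathcal D\otimes_KM)=0.$$

Now let $I$ be a finitely generated left ideal, and take an exact sequence $0\to P\to R^k\to I\to0$. The module $P$ is projective. Since $\operatorname{Tor}_1^R(\mathcal D,I)=\operatorname{Tor}_2^R(\mathcal D,R/I)=0$, the space $\mathcal D\otimes_RP$ is finite-dimensional.

Write $P$ as a summand of a free module $R^{(J)}$. Its span in $\mathcal D^{(J)}$ involves only finitely many coordinates. Thus $P$ is a summand of a finitely generated free module, and $I$ is finitely presented. Right coherence follows using the anti-automorphism $g\mapsto g^{-1}$. ∎

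*Proof of Corollary C.* The Linnell division ring of $\mathbb C[G]$ is Hughes-free [JLÁ20]. By uniqueness and Theorem A, it is universal.

Let $\sigma$ be the representation on $V$. Apply $g\mapsto\sigma(g)g$ to the entries of a differential $\partial$ of $C_*$. By [KS21, Theorem 4.4], the resulting matrix has $\mathcal D$-rank $\dim V\cdot\operatorname{rank}_{\mathcal D}\partial$. Its image under the augmentation is $\partial\otimes V$. Universality gives
$$\operatorname{rank}_{\mathbb C}(\partial\otimes V)\le\dim V\cdot\operatorname{rank}_{\mathcal D}\partial.$$
Apply this to the differentials entering and leaving degree $i$. ∎
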